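\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\E}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\e}{\varepsilon}
\newcommand{\fy}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\p}{\partial}
\newcommand{\ang}[1]{\langle #1\rangle}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}

\title[Localized degree one wave maps]{Blow-up, scattering and flattening of localized degree one equivariant wave maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the dynamics of $1$-equivariant wave maps $\R^{1+2}\to\mathbb S^2$ near the harmonic map $Q$, for perturbations in a weighted energy space. A Lipschitz hypersurface of solutions that scatter to $Q$ separates an open set of solutions that blow up in finite time from an open set of global solutions whose scale grows like $t\exp(-(1+o(1))\sqrt{\log t})$. This proves a conjecture of Bejenaru, Krieger and Tataru. We also prove a dichotomy, with the same law, for localized global solutions of degree one and energy below $3\E(Q)$.
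\end{abstract}

\maketitle

\section{Introduction}

A $1$-equivariant map $(\sin\psi\cos\theta,\sin\psi\sin\theta,\cos\psi)$ from $\R^{1+2}$ to $\mathbb S^2$, with $\psi=\psi(t,r)$, is a wave map when
\begin{equation}\label{wm}
\psi_{tt}-\psi_{rr}-\frac1r\psi_r+\frac{\sin2\psi}{2r^2}=0 .
\end{equation}
We write $\vec\psi=(\psi,\psi_t)$. The flow conserves the energy
\[
\E(\vec\psi)=\int_0^\infty\Big(\psi_t^2+\psi_r^2+\frac{\sin^2\psi}{r^2}\Big)r\,dr .
\]
The degree one class $\HH_1$ consists of the finite energy pairs $(\psi_0,\psi_1)$ with $\psi_0(0)=0$ and $\psi_0(\infty)=\pi$. It is an affine space over $H\times L^2$, where
\[
\|(h_0,h_1)\|_{H\times L^2}^2=\int_0^\infty\Big((\p_rh_0)^2+\frac{h_0^2}{r^2}+h_1^2\Big)r\,dr .
\]
The least energy in $\HH_1$ is $\E(Q)=4$. It is attained at the harmonic maps $Q_\la(r)=Q(r/\la)$, where $Q(r)=2\arctan r$.

C\^ote, Kenig, Lawrie and Schlag \cite{CKLS2} proved that a global solution in $\HH_1$ with energy below $3\E(Q)$ decomposes as
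\begin{equation}\label{dec}
\vec\psi(t)=(Q_{\la(t)},0)+\vec\fy_L(t)+o_{H\times L^2}(1),\qquad \la(t)=o(t),
\end{equation}
where $\fy_L$ is a finite energy solution of $\fy_{tt}-\fy_{rr}-r^{-1}\fy_r+r^{-2}\fy=0$. They left the behavior of $\la(t)$ open and singled out three possibilities: scattering to a harmonic map ($\la\to\la_0>0$), infinite time blow-up ($\la\to0$) and flattening ($\la\to\infty$). The decomposition has since been extended to all energies \cite{DKMM,JL2}, but these results do not determine the scales. Pillai \cite{Pi1,Pi2} showed that a great variety of scales occurs in the energy space, among them $(\log t)^{-b}$, small positive and negative powers of $t$, and oscillating functions. His solutions are driven by radiation with a prescribed tail.

The natural question is therefore what happens for localized data. Bejenaru, Krieger and Tataru \cite[Section 1]{BKT} conjectured that, near $Q$ in a topology stronger than the energy, a codimension one set of data gives solutions with $\la(t)\simeq1$, and that this set separates finite time blow-up from flattening. They constructed a codimension two family with $\la(t)\simeq 1$.

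We prove this conjecture and find the rate of flattening. Let $\XX$ be the Hilbert space with norm
\[
\|(h_0,h_1)\|_\XX^2=\int_0^\infty(1+r^2)\Big((\p_rh_0)^2+\frac{h_0^2}{r^2}+h_1^2\Big)r\,dr .
\]

\begin{thm}[Dynamics near $Q$]\label{T1}
There are a smooth, compactly supported $\vec e\in\XX$, a closed hyperplane $\mathcal Y\subset\XX$ with $\vec e\notin\mathcal Y$, numbers $\rho,\rho'>0$ and a Lipschitz function
\[
\sigma_*:\{\vec h\in\mathcal Y:\|\vec h\|_\XX<\rho'\}\to(-\rho,\rho),\qquad\sigma_*(0)=0,
\]
with the following property. Let $\psi$ be the solution with data $(Q,0)+\vec h+\sigma\vec e$, where $\vec h\in\mathcal Y$, $\|\vec h\|_\XX<\rho'$ and $|\sigma|<\rho$.
\begin{itemize}
\item[$(1)$] \textbf{Blow-up.} If $\sigma<\sigma_*(\vec h)$, then $\psi$ blows up in finite positive time.
\item[$(2)$] \textbf{Scattering to $Q$.} If $\sigma=\sigma_*(\vec h)$, then $\psi$ exists for all $t\ge0$ and \eqref{dec} holds with $\la(t)\equiv1$.
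\item[$(3)$] \textbf{Flattening.} If $\sigma>\sigma_*(\vec h)$, then $\psi$ exists for all $t\ge0$ and \eqref{dec} holds with
\begin{equation}\label{law}
\la(t)=t\exp\big(-(1+o(1))\sqrt{\log t}\,\big).
\end{equation}
\end{itemize}
\end{thm}

The law \eqref{law} is not confined to small perturbations. For $\al\ge0$ let $\HH_1^\al$ be the set of $(\psi_0,\psi_1)\in\HH_1$ such that $h=\psi_0-\pi+2\al/r$ satisfies
\[
\int_1^\infty\big(r^2(\p_rh)^2+h^2+r^2\psi_1^2\big)r\,dr<\infty .
\]
If $\al>0$, then $\HH_1^\al=(Q_\al,0)+\XX$. The class $\HH_1^0$ contains all degree one data that are constant outside a ball.

\begin{thm}[Localized global solutions below $3\E(Q)$]\label{T2}
Let $\al\ge0$ and let $\psi$ be a forward global solution with data in $\HH_1^\al$ and $\E(\vec\psi)<3\E(Q)$. If $\al>0$, assume also that $\liminf_{t\to\infty}\la(t)>0$ in \eqref{dec}. Then either \eqref{law} holds, or $\la$ can be chosen so that
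\[
\la(t)=\al+O\big((\log t)^{-1/2}\big).
\]
\end{thm}

\begin{rem}
Thus the limiting scale is read off from the tail of the data. A global solution of degree one and energy below $3\E(Q)$ whose data are constant outside a ball never scatters to a harmonic map. It either flattens according to \eqref{law} or blows up in infinite time.
\end{rem}

\begin{rem}
No regularity beyond the energy class is needed. Since $\vec e$ is smooth and compactly supported, Theorem~\ref{T1} restricts to spaces of smoother and more rapidly decaying data, which is the setting of \cite{BKT}. Theorem~\ref{T1} shows that $\liminf\la>0$ for all global solutions near $Q$. We do not prove this at large energy, and we do not determine the rate of blow-up in case $(1)$.
\end{rem}

\begin{rem}
Finite time blow-up for \eqref{wm} was previously obtained from specially prepared data, by Krieger, Schlag and Tataru \cite{KST} and by Rapha\"el and Rodnianski \cite{RR}; see also \cite{Ro,JLR,Je}, and \cite{RS} for higher equivariance. The law \eqref{law} is the expanding counterpart of the stable blow-up rate $(T-t)e^{-\sqrt{|\log(T-t)|}+O(1)}$ of \cite{RR,Ki}. The model for Theorem~\ref{T1} is the description of the flow near the soliton of the critical gKdV equation in \cite{MMR,MMNR}.
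\end{rem}

The proofs use only multipliers, and rest on two monotone quantities. The first is the momentum $B\approx-2\la'\log(t/\la)$. After a nonlocal correction, its derivative is a positive quadratic form up to cubic terms. The second is a conformal energy $\KK$. Up to small terms, it is a sum of squares minus a term of size $(\la-\al)^2$, and it decreases. Either $\KK$ dominates $(\la-\al)^2\log(t/\la)$ for all time, and then $\la\to\al$, or $|\la-\al|$ begins to grow linearly. This growth ends in collapse or in flattening according to the sign of $\la-\al$. In the second case $B'\approx(\la')^2/\la$, which gives \eqref{law}.

Several tools are borrowed. The factorization of the linearized operator is used in \cite{RS,RR,BKT}. Correcting the momentum by quadratic terms to get a one-sided bound for its derivative is an idea of \cite{JL1,Ro}, where the correction is a localized virial. The radial and conformal multipliers go back to Morawetz \cite{Mo1,Mo2}, and the multiplier in Section~\ref{S6} is of the type introduced in \cite{DR}.

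\section{Preliminaries}

We write $\ang{u,v}=\int_0^\infty uv\,r\,dr$ and $\|u\|^2=\ang{u,u}$. A subscript such as $\|u\|_{r\le R}$ restricts the domain. Integrals without limits are over $(0,\infty)$. We fix a smooth $\zeta$ with $0\le\zeta\le1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

\subsection{Known results}
Equation \eqref{wm} is locally well posed in $\HH_1$, with finite speed of propagation and persistence of smoothness \cite{STZ}. The solution depends continuously on the data on compact subintervals of its lifespan $[0,T_+)$.

\begin{thm}[\cite{CKLS1,CKLS2}]\label{ckls}
Let $\vec\psi(0)\in\HH_1$ and $\E(\vec\psi)<3\E(Q)$. If $T_+=\infty$, then \eqref{dec} holds. If $T_+<\infty$, then $\vec\psi(t)=(Q_{\la(t)},0)+\vec\fy+o_{H\times L^2}(1)$ as $t\to T_+$, with a fixed $\vec\fy\in H\times L^2$ and $\la(t)=o(T_+-t)$.
\end{thm}

By \cite{CKS}, $\limsup_{t\to\infty}\|\vec\fy_L(t)\|_{H\times L^2(|r-t|\ge R)}\to0$ as $R\to\infty$. Hence
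\begin{equation}\label{lin}
\|\fy_L(t)\|_{L^\infty}+\|\fy_L(t)/r\|+\|\p_t\fy_L(t)\|_{r\le t/2}\to0 .
\end{equation}
We also use the variational stability of $Q$, see \cite{Co} and \cite[Section 1]{BKT}. For $\vec\psi\in\HH_1$ with energy close to $4$,
\begin{equation}\label{var}
\inf_{\la>0}\|\vec\psi-(Q_\la,0)\|_{H\times L^2}^2\simeq\E(\vec\psi)-4 .
\end{equation}

The difference of two solutions solves a linear wave equation with a potential bounded by $r^{-2}$. Apply the energy inequality for this equation on large dyadic annuli and sum with weights. It follows that the flow preserves $\HH_1^\al$ and is continuous for the distance of $\XX$. Smooth data equal to $(Q_\al,0)$ for large $r$, with $Q_0:=\pi$, are dense in $\HH^\al_1$. All identities below are computed for such data and extend by continuity.

\subsection{Modulation}
Fix $Z\in C_c^\infty(0,\infty)$ with $Z\ge0$ and $Z>0$ on $[\frac13,8]$. Suppose that $\psi(t)$ is close in $L^\infty$ to some $Q_\mu$. The implicit function theorem gives a unique $C^1$ function $\la(t)$, with $|\la/\mu-1|\lesssim\|\psi-Q_\mu\|_{L^\infty}$, such that
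\begin{equation}\label{orth}
\psi=Q_\la+g,\qquad\int Z(r/\la)\,g\,dr=0 .
\end{equation}
From now on $\la$ denotes this function. In the situation of \eqref{dec}, its ratio to the scale appearing there tends to $1$. If $\E(\vec\psi)-4\lesssim\eta^2$ with $\eta$ small, then $\|(g,\psi_t)\|_{H\times L^2}\lesssim\eta$ at all times, by \eqref{var}.

Put $y=r/\la$, $b=\la'$, $p=\psi_t$, and
\[
s=\sin Q_\la=\frac{2y}{1+y^2},\qquad c=\cos Q_\la,\qquad \om=1+c=\frac2{1+y^2},\qquad f=\frac{1-c}2=\frac{y^2}{1+y^2}.
\]
Then $rs_r=sc$, $rc_r=-s^2$, $rf_r=\om f=s^2/2$, $s/\la=2f/r$, $\om y=s$ and $\int s^3dy=2$. Let
\[
A=\p_r-\frac cr,\qquad A^*=-\p_r-\frac\om r,\qquad a=Ag .
\]
We have $As=0$, and \eqref{wm} becomes
\begin{equation}\label{sys}
g_t=p+\frac b\la s,\qquad p_t=-A^*a-\frac n{r^2},\qquad a_t=Ap-\frac b\la\frac{s^2g}r .
\end{equation}
Here $n=\frac12\sin(2Q_\la+2g)-sc-g\cos2Q_\la=-2scg^2+O(|g|^3)$. Its primitive $\NN$ in the variable $g$, vanishing at $g=0$, satisfies $|\NN|\lesssim s|g|^3+g^4$ and
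\begin{equation}\label{NN}
\NN_t=np-2\frac b\la s^2cg^2,\qquad \NN_r=ng_r+\frac sr(n+2scg^2).
\end{equation}

\subsection{The momentum}
Define
\[
P(r)=\int_0^rfp\,dr',\qquad B=P(\infty),\qquad D=\int\frac{P^2}{y^3}\,dy,\qquad G=\int\frac{fg^2}{y^2}\,dy .
\]
Since $s^2p=2\om P_r$, an integration by parts and Cauchy--Schwarz give
\begin{equation}\label{weak}
\Big|\int_0^rs^2wp\,dr'\Big|\lesssim\om|P|+\sqrt D\qquad\text{if }|w|+|yw_y|\lesssim1 .
\end{equation}
Differentiating \eqref{orth}, we obtain
\begin{equation}\label{mod}
b\int(Zs-yZ'g)\,dy=-\int Zp\,dr,\qquad\text{so that}\qquad b^2\lesssim D .
\end{equation}
Because $fp_t=\p_r(fa)-fn/r^2$, we have $P_t=fa+\Pi$, where
\begin{equation}\label{Pi}
\Pi(r)=-\int_0^r\Big(\frac{fn}{r'^2}+\frac b{2\la}s^2p\Big)dr',\qquad \la|\Pi|\lesssim G+|b|(\om|P|+\sqrt D).
\end{equation}
In particular $B'=\Pi(\infty)$, and
\begin{equation}\label{B'}
\la B'=\int\frac{s^2cg^2}r\,dr-\frac b2\int s^2p\,dr+O(\|g\|_{L^\infty}G).
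\end{equation}
For a weight $\varpi(y)$ put $K[\varpi]=\int\varpi Pg\,dy$. Using $\la p=P_y/f$ and integrating by parts, we find
\begin{equation}\label{K'}
\begin{aligned}
\la K[\varpi]'={}&-\int\Big(\frac{(\varpi f)'}2+\frac{\varpi fc}y\Big)g^2dy-\frac12\int\Big(\frac\varpi f\Big)'P^2dy+b\int\varpi sP\,dy\\
&+\int\big(\la\varpi\Pi-b(y\varpi)'P\big)g\,dy .
\end{aligned}
\end{equation}

\begin{lem}\label{Lmom}
The correction $K=K[\om]$ satisfies $|K|\lesssim\sqrt D\,\|g/r\|$ and
\[
\la(B+K)'=2D+O\big(\|g\|_{L^\infty}G+\|g/r\|D\big).
\]
\end{lem}

\begin{proof}
The first bound is Cauchy--Schwarz. We have $\om f=s^2/2$, $\om/f=2/y^2$ and $\int\om sP\,dy=\frac12\int s^2p\,dr$. So for $\varpi=\om$ the first line of \eqref{K'} equals
\[
-\int\frac{s^2cg^2}r\,dr+2D+\frac b2\int s^2p\,dr .
\]
By \eqref{Pi}, the second line is $O(\|g\|_{L^\infty}G+|b|\sqrt D\,\|g/r\|)$. Add \eqref{B'} and use \eqref{mod}.
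\end{proof}

\section{A criterion for collapse}

\begin{prop}\label{collapse}
There are $\eta_0,C>0$ with the following property. Let $\vec\psi(0)=(Q_{\la_0}+g_0,\psi_1)$, where $(g_0,\psi_1)$ is supported in $r\le R$, $R\ge\la_0$, and $\|(g_0,\psi_1)\|_{H\times L^2}\le\eta\le\eta_0$. If $0<T\le R$ and
\[
T\int\frac{r^2}{\la_0^2+r^2}\,\psi_1\,dr>2\la_0\log\frac R{\la_0}+C(\la_0+R\eta),
\]
then $T_+\le T$.
\end{prop}

\begin{proof}
Suppose that $T_+>T$. By approximation we may assume that the solution is smooth. We have $\|(g,p)\|_{H\times L^2}\lesssim\eta$ and $|P|\lesssim\eta\min(y^2,\log^{1/2}(2+y))$. Put
\[
N=\int\frac{g^2}{y^2}\,dy\ge G,\qquad D_1=\int P^2\big(y^{-13/4}+y^{-11/4}\big)dy .
\]
We first construct a function $\mathcal J=O(\eta^2)$ such that
\begin{equation}\label{led}
\la\mathcal J'\ge\tfrac12N-CD .
\end{equation}

Let $J=\ang{p,2g_r+g/r}$. By \eqref{sys} and integration by parts,
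\[
\la J'=-\int\Big(\frac3{2y^2}-\frac{32y^2}{(1+y^2)^3}\Big)g^2dy+b\int(1+2c)sp\,dr-\la\int n\Big(2g_r+\frac gr\Big)\frac{dr}r .
\]
The last term is $O(\eta N)$ by \eqref{NN}. The middle term is $O(|b|\int|P|y^{-2}dy)=O(|b|\sqrt{D_1})$. The coefficient of $g^2$ in parentheses is at least $y^{-2}$ outside $[\frac13,8]$. Hence
\begin{equation}\label{led1}
-\la J'\ge(1-C\eta)N-C_1\int\frac{Zg^2}s\,dy-C|b|\sqrt{D_1}.
\end{equation}

Next let $\Xi=\int_0^yZg\,dy'$. By \eqref{orth}, $\Xi$ vanishes outside a fixed compact interval of values of $y$. On that interval, \eqref{sys}, \eqref{weak} and \eqref{mod} give $\la|\p_t\Xi|\lesssim|P|+\sqrt D$. Put $J_1=\int P\,\Xi\,(fs)^{-1}dy$. Since $\la a/s=\p_y(g/s)$, formula \eqref{Pi} yields
\begin{equation}\label{led2}
\la J_1'=-\int\frac{Zg^2}s\,dy+O(D+\eta N).
\end{equation}

Finally let $J_2=K[\varpi]$ with $\varpi=f\cdot(y^{-9/4}+y^{-7/4})$. In \eqref{K'} the first term is $O(N)$, the second is at least $\frac78D_1$, and the third is $O(|b|\sqrt D)$. The second line is $O(\eta N+\eta|b|\sqrt N)$. Thus
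\begin{equation}\label{led3}
\la J_2'\ge\tfrac78D_1-C(N+D).
\end{equation}
The three functionals are $O(\eta^2)$. By \eqref{led1}--\eqref{led3} and $b^2\lesssim D$, the function $\mathcal J=-J-C_1J_1+\kappa J_2$ satisfies \eqref{led} if $\kappa>0$ and then $\eta_0$ are small.

By Lemma~\ref{Lmom} and \eqref{led}, the function $B+K+\kappa'\mathcal J$ is nondecreasing if $\kappa'>0$ and then $\eta_0$ are small. Hence $B(t)\ge B(0)-C\eta^2$. Now consider
\[
Y(t)=\frac12\int\big[(\psi-\sin\psi)-(Q_{\la_0}-\sin Q_{\la_0})\big]dr .
\]
We have $Y'=\frac12\int(1-\cos\psi)p\,dr=B+O(\eta^2)$. Therefore
\[
Y(T)\ge-CR\eta+T\int\frac{r^2}{\la_0^2+r^2}\,\psi_1\,dr .
\]
On the other hand, the integrand of $Y(T)$ vanishes for $r\ge2R$, and $\psi-\sin\psi\le\pi+C\eta$. Since $\pi-Q_{\la_0}+\sin Q_{\la_0}\le\min(\pi+1,4\la_0/r)$, we get $Y(T)\le2\la_0\log(R/\la_0)+C(\la_0+R\eta)$. This contradicts the hypothesis.
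\end{proof}

\section{The conformal energy}

By scaling we may take $\al\in\{0,1\}$. Fix $\nu\in(0,1)$. In this section and the next, $\psi$ is a solution in $\HH_1^\al$ with energy at most $3\E(Q)$, decomposed as in \eqref{orth}. We work on a time interval where $t\ge1$ and
\begin{equation}\label{H}
\e(t):=\|g\|_{L^\infty}+\|g/r\|+|b|+\frac\la t\le\e_0,\qquad\la\ge\nu\al .\tag{H}
\end{equation}
The small number $\e_0$ and the implicit constants depend only on $\nu$. Put
\[
\ell=\la-\al,\qquad L=\log\frac t\la,\qquad k=g-\frac\ell\la s .
\]
Then $|\ell|+\al\lesssim\la$ and $L\ge\log(1/\e_0)$. The function $k$ lies in $L^2(r\,dr)$, because the tails of order $1/r$ cancel. It satisfies
\begin{equation}\label{kt}
Ak=a,\qquad k_t=p+\frac{\ell b}{\la^2}s\om .
\end{equation}
The following quantities play the role of the scaling and boost derivatives of the perturbation:
\[
U=tp+ra-k,\qquad V=ta+rp .
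\]
We set
\[
M^2=\|U\|^2+\|V\|^2+\ell^2,\qquad m=M/t .
\]

\subsection{Coercivity}
Let $\hat g=k+(\ell/\la)s\,\zeta(r/t)$. Thus $\hat g=g$ for $r\le t$.

\begin{lem}\label{Lco}
We have
\begin{gather}
\|(t+r)\hat g/r\|\lesssim M,\qquad g^2\lesssim\frac{M\|g_r\|}{t+r},\label{co1}\\
\|g/r\|+\|a\|_{r\le t/2}+\|(1+y)^{-1}(p+a)\|+\sqrt D+|b|\lesssim m,\label{co2}\\
tB=-2\ell L+O(M\sqrt L).\label{co3}
\end{gather}
Moreover, if $|w|+|yw_y|\lesssim(1+y)^{-1}$, then
\begin{equation}\label{co4}
\Big|\int wpg\,dr\Big|\lesssim m^2 .
\end{equation}
\end{lem}

\begin{proof}
Since $tV-rU=(t^2-r^2)a+rk$ and $s/\la\le2/r$, we have
\begin{equation}\label{ode}
(t^2-r^2)A\hat g+r\hat g=\Theta,\qquad\|\Theta/(t+r)\|\lesssim M .
\end{equation}
Multiply by $-c\hat g$ and integrate in $dr$. This gives
\[
\int\Big(\frac{t^2+r^2}r-\frac32s^2\,\frac{t^2-r^2}r-2\om r\Big)\hat g^2\,dr\lesssim M\|(t+r)\hat g/r\| .
\]
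The term $2\om r\le4\la^2/r$ is absorbed by the first one. So is the term containing $s^2$, outside an interval $I=[\la/R,R\la]$ with a large absolute $R$, which we take to contain the support of $Z(r/\la)$. On $I$ we have $a=s\,\p_r(g/s)$. Hence \eqref{orth}, Poincar\'e's inequality and \eqref{ode} give
\[
t\|g/r\|_I\lesssim t\|a\|_I\lesssim M+(\la/t)^2\,t\|\hat g/r\| .
\]
This proves the first bound in \eqref{co1}. As $|g-\hat g|\le2|\ell|r^{-1}1_{r\ge t}$, it follows that $\|g/r\|_{r\ge r_0}\lesssim M/(t+r_0)$ for every $r_0\ge0$. This gives the second bound in \eqref{co1} and the first in \eqref{co2}. The bound for $a$ now follows from \eqref{ode}.

Next, $U+V=(t+r)(p+a)-k$. Hence
\begin{equation}\label{pa}
(t+r)(p+a)=u-\frac\ell\la s\,\zeta(r/t),\qquad\|u\|=\|U+V+\hat g\|\lesssim M,
\end{equation}
which gives the bound for $p+a$. An integration by parts shows that
\begin{equation}\label{Ppa}
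P=-fg+\int_0^rf\Big(p+a+\frac{(1+2c)g}{r'}\Big)dr' .
\end{equation}
The integral is $O(m\min(y^2,\log(2+y)))$, so $D\lesssim m^2$. The bound for $b$ follows from \eqref{mod}. Let $r\to\infty$ in \eqref{Ppa}. The last term in \eqref{pa} contributes $-2\ell(L+O(1))/t$, and all other terms contribute $O(m\sqrt L)$. This is \eqref{co3}. For \eqref{co4}, write $p=(p+a)-a$ and use $\int wag\,dr=-\int(\frac12w_r+cw/r)g^2dr$.
\end{proof}

The scale $\la$ may oscillate rapidly, so we also use an averaged version of $\ell$. Put
\[
\xi=\zeta(4r/t),\qquad x=\int\xi fk\,dr,\qquad z=-\frac x{2L}.
\]

\begin{lem}\label{Lx}
We have $z=\ell+O(M/L)$, and
\[
t\int\xi fp\,dr=x+O(M\sqrt L),\qquad tx'=x+O(M\sqrt L).
\]
\end{lem}

\begin{proof}
By \eqref{co2}, $\int_0^{t/2}(|g|+r|a|)\,dr\lesssim M$. Also $\int\xi fs\,dy=2L+O(1)$. The first claim follows. The second follows from $tp=k+U-ra$ and $\int\xi f|U|\,dr\lesssim M\sqrt L$. By \eqref{kt} and $|\ell|\lesssim\la$, we have $x'=\int\xi fp\,dr+O(|b|+m)$, which gives the third.
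\end{proof}

\subsection{Monotonicity}
Let $\Phi(\la)=4\int_\al^\la(\mu-\al)^2\mu^{-1}d\mu$. Under \eqref{H} we have $|\Phi|\lesssim\ell^2$, and $\Phi\sim2\la^2$ as $\la\to\infty$. Let $W=2\int(t^2+r^2)\NN\,dr/r$ and
\[
\KK=\|U\|^2+\|V\|^2-4\ell^2+\Phi+W+4\ell\int s^2g\,dr+4t\ang{\om p,g}+4t(\la+\al)K .
\]

\begin{prop}\label{Pmon}
We have
\begin{align}
\KK&=\|U\|^2+\|V\|^2-4\ell^2+\Phi+O(\e M^2),\label{Ksize}\\
\KK'&=-8t\Big(1+\frac\al\la\Big)D+O\Big(\frac{\e M^2}t\Big).\label{Kder}
\end{align}
In particular, $|\KK|\lesssim M^2$ and $M^2\le 2\KK+C\ell^2$.
\end{prop}

\begin{proof}
By Lemmas \ref{Lmom} and \ref{Lco},
\begin{equation}\label{small}
\Big|\int s^2g\,dr\Big|\lesssim\la m,\qquad|\ang{\om p,g}|\lesssim\la m^2,\qquad|K|\lesssim m^2 .
\end{equation}
So the last three terms of $\KK$ are $O(\e M^2)$. The part of $W$ in $r\le t$ is $O(t^2\|g\|_{L^\infty}m^2)$. For $r\ge t$ we use $g^2\lesssim\hat g^2+\ell^2/r^2$ and $s\lesssim\la/t$, and obtain $O(\e M^2)$ again. This proves \eqref{Ksize}.

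In the rest of the proof, we call a term \emph{negligible} if it is $O(\e tm^2)$. Recall that $|\ell|\le tm$, $\la\le\e t$ and $|b|\lesssim\min(\e,m)$.

\emph{Step 1.} By \eqref{sys} and \eqref{kt},
\begin{align*}
U_t&=-A^*V-2\om p-\frac{tn}{r^2}-\frac b\la s^2g-\frac{\ell b}{\la^2}s\om,\\
V_t&=AU+2\om a-\frac nr-\frac{tb}\la\frac{s^2g}r .
\end{align*}
We have $tU+rV=(t^2+r^2)p+2tra-tk$ and $rU+tV=(t^2+r^2)a+2trp-rk$. By \eqref{NN} and the identity
\begin{equation}\label{sga}
s^2ga=\p_r(s^2g^2/2)-2s^2cg^2/r,
\end{equation}
all terms carrying the weight $t^2+r^2$ cancel against $W'$. What remains is
\begin{equation}\label{step1}
\begin{aligned}
\big(\|U\|^2+\|V\|^2+W\big)'={}&4t\ang{\om,a^2-p^2}+4\ang{\om p,k}-\frac{2\ell b}\la\int s^2U\,dr\\
&+t\int\Big(\frac{4\NN}r-4na+\frac{2nk}r\Big)dr+\frac{2b}\la\ang{s^2g,\,g+k-2tp}.
\end{aligned}
\end{equation}

\emph{Step 2.} The last term of \eqref{step1} is $O(|b|(\la m^2+|\ell|m+tm^2))$ by Lemma~\ref{Lco}, hence negligible. The integrals of $\NN/r$, $ng/r$ and $na$ are $O(\|g\|_{L^\infty}m^2)$, where for $na$ we use \eqref{NN}. Thus, up to negligible terms, the fourth term of \eqref{step1} equals $-4t\ell\int fnr^{-2}dr$.

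In the third term insert $U=tp+(ra-g)+\ell s/\la$. After an integration by parts, $\int s^2(ra-g)\,dr=O(\la m)$. So, up to negligible terms, the third term equals
\[
-\frac{2t\ell b}\la\int s^2p\,dr-\frac{4\ell^2b}\la .
\]
By \eqref{Pi}, the third and fourth terms together equal $4t\ell B'-\Phi'$, where $\Phi'$ is the time derivative.

The second term is $4\ang{\om p,g}-4\ell\int s^2p\,dr$. Since
\[
\Big(\int s^2g\,dr\Big)'=\int s^2p\,dr+2b+O(|b|m),
\]
it equals $(4\ell^2-4\ell\int s^2g\,dr)'$ up to negligible terms, by \eqref{small}.

\emph{Step 3.} We have $\om_t=bs^2/\la$ and $A(\om g)=\om a-s^2g/r$. By \eqref{sys}, \eqref{co4} and \eqref{sga},
\begin{equation}\label{lag}
\ang{\om p,g}'=\ang{\om,p^2-a^2}+b\int s^2p\,dr-2\int\frac{s^2cg^2}r\,dr+O(\e m^2).
\end{equation}
Comparison with \eqref{B'} shows that the first term of \eqref{step1} equals $-(4t\ang{\om p,g})'-8t\la B'$ up to negligible terms. Since $2\la-\ell=\la+\al$ and $(\la+t|b|)K$ is negligible, we conclude that
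\[
\KK'=-4t(\la+\al)(B+K)'+O(\e tm^2).
\]
Lemma~\ref{Lmom} and $G\lesssim m^2$ now give \eqref{Kder}.
\end{proof}

\section{Asymptotics of the scale}

We fix a small $\de>0$, and then decrease $\e_0$ so that $\de^2L$ is large. We say that the solution \emph{exits} at time $t$ if
\begin{equation}\label{E}
\KK<\de^2Lz^2 .\tag{E}
\end{equation}
This is an open condition. By Proposition~\ref{Pmon} and Lemma~\ref{Lx}, it implies
\begin{equation}\label{Ec}
z\ne0,\qquad M\lesssim\de\sqrt L\,|z|,\qquad z=\ell\,(1+O(L^{-1/2})).
\end{equation}

\subsection{The two regimes}

\begin{lem}\label{Lexit}
Suppose that \eqref{H} holds on $[t_1,t_2)$ and that \eqref{E} holds at $t_1$. Then on $[t_1,t_2)$ condition \eqref{E} holds, $\ell$ keeps its sign, and
\[
|z(t)|\ge|z(t_1)|(t/t_1)^{3/4},\qquad|\ell|/t\lesssim\|p\| .
\]
If $t_2=\infty$, then $M\lesssim|\ell|$ and $tz'/z=1+O(L^{-1/2})$ for large $t$.
\end{lem}

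\begin{proof}
We have $|tL'|\lesssim1+M/\la$. As long as \eqref{E} holds, \eqref{Ec} and Lemma~\ref{Lx} give
\begin{equation}\label{z'}
tz'=z+O(M/\sqrt L)=(1+O(\de))z,\qquad|tL'|\lesssim\sqrt L .
\end{equation}
Let $\varrho=\KK/z^2$. By Proposition~\ref{Pmon}, $M^2/z^2\le C\max(\varrho,1)$, and
\[
t\varrho'\le-\varrho+C\qquad\text{whenever }\varrho\ge0 .
\]
Hence $\varrho/L$ is strictly decreasing whenever it is close to $\de^2$, and \eqref{E} persists. The growth of $|z|$ follows from \eqref{z'}. If $t_2=\infty$, then $\varrho\le C$ eventually, which gives the last assertion. Finally, $tp=(U+g-ra)-\ell s/\la$. In $L^2(r\le t/2)$ the first term has norm $O(M)$ and the second has norm $\simeq|\ell|\sqrt L$. So $|\ell|\lesssim t\|p\|$ by \eqref{Ec}.
\end{proof}

\begin{lem}\label{Ltrap}
Suppose that \eqref{H} holds and \eqref{E} fails on $[t_0,t_1)$. Then on this interval
\[
M\le C_*M(t_0),\qquad|\ell|\le C_*M(t_0)/\sqrt L .
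\]
Here $C_*$ depends only on $\nu$, $\de$ and an upper bound for $M(t_0)$.
\end{lem}

\begin{proof}
We have $\ell^2\lesssim\KK/(\de^2L)+M^2/L^2$. Hence $M^2\simeq\KK$ and $\ell^2\lesssim M^2/(\de^2L)$. By \eqref{Kder}, $\KK'\le C\e\KK/t$. If $C\e_0\le\frac12$, this first gives $M\lesssim M(t_0)t^{1/4}$. By Lemma~\ref{Lco} and $\la\le1+M$,
\[
\e\lesssim\big((1+M)/t\big)^{1/2}\lesssim(1+M(t_0))^{1/2}\,t^{-3/8}.
\]
Thus $\e/t$ is integrable, and Gronwall's inequality completes the proof.
\end{proof}

\subsection{The rate of flattening}

\begin{prop}\label{Prate}
Suppose that \eqref{H} holds on $[t_1,\infty)$, that $\e(t)\to0$, and that \eqref{E} holds at $t_1$. Then \eqref{law} holds.
\end{prop}

\begin{proof}
By Lemma~\ref{Lexit}, $|\ell|\to\infty$. Hence $\la\sim\ell\sim z\to\infty$, $M\lesssim\la$ and $tz'/z\to1$. It follows that
\begin{equation}\label{rv}
\frac{\la(\theta T)}{\la(T)}\to\theta\ \text{ uniformly for }\theta\in[1,2],\qquad\int_{t_1}^T\frac{\la^2}t\,dt\sim\frac{\la(T)^2}2 .
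\end{equation}
We claim that
\begin{equation}\label{I}
I(T):=\int_{t_1}^T8tD\,dt\sim2\la(T)^2 .
\end{equation}
By \eqref{Ksize}, $\KK\ge-(2+o(1))\la^2$. With \eqref{Kder} and \eqref{rv}, this gives the upper bound.

For the lower bound, let
\[
P_*(y)=\int_0^yfs\,dy'=\log(1+y^2)-f,\qquad Z_*(y)=f\int_y^\infty\frac{P_*}{y'^3}\,dy'=\frac{\log(1+y^2)}{2(1+y^2)} .
\]
Then $\int Z_*p\,dr=\int PP_*y^{-3}dy$ and $\int P_*^2y^{-3}dy=\int Z_*s\,dy=\frac12$. By Cauchy--Schwarz, $D\ge2(\int Z_*p\,dr)^2$. The function $\tilde\la=\la-2\int Z_*g\,dr$ satisfies $\tilde\la\sim\la$ and
\[
\tilde\la'=-2\int Z_*p\,dr+O(|b|\,\|g\|_{L^\infty}).
\]
Since $D+b^2\lesssim\la^2/t^2$, we obtain
\[
8tD\ge4t(\tilde\la')^2-o(\la^2/t)\ge8\tilde\la\tilde\la'-4\tilde\la^2/t-o(\la^2/t).
\]
Integrating and using \eqref{rv} proves \eqref{I}.

Let $\beta=\la(T)/T$ and $\tilde B=B+K$. By Lemma~\ref{Lmom}, \eqref{rv} and \eqref{I},
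\[
\tilde B(2T)-\tilde B(T)=\int_T^{2T}\frac{dI}{4t\la}+o(\beta)=(\log2+o(1))\,\beta .
\]
By \eqref{co3}, $\tilde B(T)\sim-2\beta L(T)$. Hence $\Lambda=-\log|\tilde B|$ satisfies $\Lambda\sim L$ and
\[
\Lambda(2T)-\Lambda(T)=\frac{\log2+o(1)}{2L(T)} .
\]
Therefore $\Lambda(2T)^2-\Lambda(T)^2\to\log2$. Summing over dyadic intervals gives $L^2\sim\Lambda^2\sim\log t$, which is \eqref{law}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
By \eqref{dec}, \eqref{lin} and \eqref{mod}, the decomposition \eqref{orth} is defined for large $t$ and $\e(t)\to0$. So \eqref{H} holds on some $[t_0,\infty)$, for some $\nu$. If \eqref{E} holds at some time $t\ge t_0$, Proposition~\ref{Prate} gives \eqref{law}. Otherwise Lemma~\ref{Ltrap} applies. Then $\la$ is bounded, so $L\ge\log t-C$ and $|\la-\al|\lesssim(\log t)^{-1/2}$.
\end{proof}

\section{The threshold near $Q$}\label{S6}

We now take $\al=1$ and $\nu=\frac1{10}$. It is convenient to prescribe the data at a large fixed time $t_0$. Let
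\[
\vec e=-\sin Q\;\zeta(r/t_0)\,\big(1,\;t_0^{-1}\big),\qquad\mathcal Y=\Big\{\vec h\in\XX:\int Z(r)h_0\,dr=0\Big\}.
\]
We consider data in a ball of radius $\rho_0$ about $(Q,0)$ in $\XX$, where $\rho_0$ is small depending on $t_0$. Then $\|(g,p)\|_{H\times L^2}\lesssim\rho_0$ at all times, and $M(t_0)\lesssim m_0:=t_0\rho_0$. Condition \eqref{H} holds as long as $\frac1{10}\le\la\le\e_0t/2$. By Theorem~\ref{ckls}, the solution cannot blow up while $\la\ge\frac1{10}$.

By Lemma~\ref{Ltrap}, $|\ell|\lesssim m_0$ until \eqref{E} first holds. In view of Lemma~\ref{Lexit}, the ball therefore splits into three disjoint sets:
\begin{itemize}
\item the open sets $\mathcal U_\pm$ of data whose solutions exit with $\pm\ell>0$, with \eqref{H} holding strictly up to the exit time;
\item the set $\mathcal M$ of data whose solutions are global and never exit.
\end{itemize}
Solutions with data in $\mathcal M$ satisfy $M\lesssim m_0$ and $\la\to1$.

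\subsection{The two open sets}

\begin{lem}\label{LU}
Solutions with data in $\mathcal U_+$ are global and satisfy \eqref{law}. Solutions with data in $\mathcal U_-$ blow up in finite time.
\end{lem}

\begin{proof}
In the first case Lemma~\ref{Lexit} gives $\la>1$ and $\la/t\lesssim\rho_0+1/t_0$ after the exit time. So \eqref{H} persists and the solution is global. As in the proof of Theorem~\ref{T2} we have $\e(t)\to0$, and Proposition~\ref{Prate} applies.

In the second case Lemma~\ref{Lexit} shows that $\la(t_2)=\frac1{10}$ at some finite time $t_2$, and that \eqref{H} and \eqref{E} hold up to and at that time. There $\ell=-\frac9{10}$ and $M\lesssim\de\sqrt L$. Consider the truncated data $(Q_\la+\xi g,\xi p)$ at time $t_2$. The perturbation is supported in $r\le R=t_2/2$. By \eqref{co2} and the formula for $tp$, its norm is at most $\eta=C\sqrt L/t_2$. By Lemma~\ref{Lx},
\[
t_2\int\xi fp\,dr=\big(\tfrac95+O(\de)\big)L\ge\tfrac32L .
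\]
With $T=t_2/5$, the hypothesis of Proposition~\ref{collapse} follows from $\frac3{10}L>\frac15L+C\sqrt L$. This holds because $L\ge\log t_0$ is large. So the truncated solution concentrates at the origin within time $t_2/5$. The two data agree on $r\le t_2/4$, and finite speed of propagation shows that $\psi$ blows up as well.
\end{proof}

\subsection{Differences of threshold solutions}

\begin{prop}\label{Pdiff}
If $t_0$ is large and $\rho_0$ is small, then the following holds. If two elements of $\mathcal M$ differ by $\sigma\vec e+\vec h$, with $\vec h\in\XX$, then $|\sigma|\le C(t_0)\|\vec h\|_\XX$.
\end{prop}

\begin{proof}
We label the two solutions by $i=1,2$. By Lemmas \ref{Lco} and \ref{Ltrap},
\begin{equation}\label{dec2}
|\la_i-1|\lesssim m_0,\qquad\|g_i/r\|+\sqrt{D_i}+|b_i|\lesssim\frac{m_0}t,\qquad g_i^2\lesssim\frac{m_0^2}{t+r}.
\end{equation}
Let $\la,s,c,\om,f,A$ refer to the first solution, and set
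\[
\mu=\la_1-\la_2,\qquad\ga=g_1-g_2,\qquad\phi=p_1-p_2 .
\]
In this proof $a=A\ga$, and $P$ and $D$ are formed from $\phi$. Let
\[
\Gamma^2=\int\frac{\ga^2\,dr}{r(1+r)},\qquad\Sigma^2=\|\phi+a\|^2+D+\Gamma^2,\qquad\tau=\frac{|\mu|}t .
\]

\emph{Step 1: the equations.} Subtracting the systems \eqref{sys} gives
\[
\ga_t=\phi+\frac{\mu'}\la s+e_1,\qquad\phi_t=-A^*a+e_2,\qquad a_t=A\phi+e_3,
\]
where
\[
e_1=b_2\Big(\frac{s_1}{\la_1}-\frac{s_2}{\la_2}\Big),\qquad e_3=Ae_1-\frac{b_1}\la\frac{s^2\ga}r .
\]
With $\bar g=|g_1|+|g_2|$, we have
\[
|e_2|\lesssim|\mu|\Big(\frac{\bar g}{(1+r)^4}+\frac{s\bar g^2}{r^2}\Big)+|\ga|\,\frac{s\bar g+\bar g^2}{r^2}.
\]
By \eqref{dec2},
\begin{equation}\label{err}
|e_1|+r|\p_re_1|\lesssim\frac{m_0\tau\,r}{(1+r)^4},\qquad\|(1+r)^{1/2}re_2\|+\|re_3\|\lesssim m_0(\Gamma+\tau).
\end{equation}
Subtract the two copies of \eqref{mod}, of the definition of $B$, and of the formula $B'=\Pi(\infty)$. Using \eqref{weak} and \eqref{dec2}, we obtain
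\begin{gather}
|\mu'|\lesssim\sqrt D+m_0(\Gamma+\tau),\label{mu'}\\
\Big|B_1-B_2-\int f\phi\,dr\Big|\lesssim m_0\tau,\qquad|B_1'-B_2'|\lesssim\frac{m_0}t(\Sigma+\tau).\label{dB}
\end{gather}

We need three more estimates. As in the proof of \eqref{co4},
\begin{equation}\label{aux1}
\Big|\int w\phi\ga\,dr\Big|\lesssim\Sigma^2\qquad\text{if }|w|+|rw_r|\lesssim(1+r)^{-1}.
\end{equation}
Formula \eqref{Ppa} and Hardy's inequality give
\begin{equation}\label{aux2}
\int P^2r^{-2}dr\lesssim\Sigma^2 .
\end{equation}
Finally, $\p_r(\ga/s)=(\phi+a)/s-P_r/(fs)$, and $|\int Z(r/\la)\ga\,dr|\lesssim m_0\tau$ by \eqref{orth}. Integrating the former, with an integration by parts in the last term, gives for each compact interval $I\subset(0,\infty)$
\begin{equation}\label{aux3}
\int_I\ga^2dr\lesssim_I\|\phi+a\|^2+D+m_0^2\tau^2 .
\end{equation}

\emph{Step 2: a monotone quantity.} We write $\mathcal R$ for terms that are $O(m_0(\Sigma^2+\tau^2))$. The equations, \eqref{weak} and \eqref{err} give
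\begin{align*}
\big(\textstyle\int r^2(\phi+a)^2dr\big)'&=2\ang{1,\,ca^2-\om\phi^2-a\phi}+\mathcal R,\\
\ang{\phi,\ga}'&=\|\phi\|^2-\|a\|^2+2\mu'\textstyle\int f\phi\,dr+\mathcal R .
\end{align*}
By \eqref{mu'} and \eqref{dB}, $(\mu(B_1-B_2))'=\mu'\int f\phi\,dr+\mathcal R$. The computations of \eqref{lag} and of Lemma~\ref{Lmom}, with $\mu'$ in the role of $b$, give
\begin{align*}
\ang{\om\phi,\ga}'&=\ang{\om,\phi^2-a^2}+\mu'\int s^2\phi\,dr-2\int\frac{s^2c\ga^2}r\,dr+\mathcal R,\\
\Big(\int\om P\ga\,dr\Big)'&=2D+\frac{\mu'}2\int s^2\phi\,dr-\int\frac{s^2c\ga^2}r\,dr+\mathcal R .
\end{align*}
In the first line the error is $\ang{\om_t\phi,\ga}+\ang{\om\phi,e_1}+\ang{\om\ga,e_2}$. In the second it is
\[
\int\Big(\om_tP\ga+\om Pe_1+\om\ga\int_0^r(fe_2+f_t\phi)\,dr'\Big)dr .
\]
Both are of type $\mathcal R$ by \eqref{weak}, \eqref{err}, \eqref{aux1} and \eqref{aux2}. Therefore
\[
F_0=\int r^2(\phi+a)^2dr-\ang{\phi,\ga}+2\mu(B_1-B_2)+2\ang{\om\phi,\ga}-4\int\om P\ga\,dr
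\]
satisfies
\[
F_0'=-\|\phi+a\|^2-8D+\mathcal R .
\]

Let $w=(r-1)/(1+r)^2$. Then
\[
\Big(\int w\ga^2dr\Big)'=\int\Big(w_r+\frac{2cw}r\Big)\ga^2dr+2\int w\ga\Big(\phi+a+\frac{\mu'}\la s+e_1\Big)dr .
\]
Outside a fixed compact interval, $w_r+2cw/r\le-1/(r(1+r))$. By \eqref{mu'} and \eqref{aux3}, the right side is at most $-\frac12\Gamma^2+C(\|\phi+a\|^2+D+m_0^2\tau^2)$. Hence, for a small absolute $\theta>0$, the function $F=F_0+\theta\int w\ga^2dr$ satisfies
\[
F'\le-\tfrac\theta4\Sigma^2+Cm_0\tau^2 .
\]
By Hardy's inequality and \eqref{mu'}, $\int_{t_0}^T\tau^2dt\lesssim\mu(t_0)^2+\int_{t_0}^T\Sigma^2dt$. Thus
\[
F(T)\le F(t_0)+Cm_0\,\mu(t_0)^2\qquad\text{for all }T\ge t_0 .
\]

\emph{Step 3: conclusion.} Since $\ang{a,\ga}=-\int(\frac12+c)\ga^2dr$, we have
\[
F\ge-C\Big(\int\ga^2dr+|\mu|\,|B_1-B_2|+\|\phi\|\,\|\ga/r\|\Big).
\]
The right side tends to $0$ as $t\to\infty$, by \eqref{co1}--\eqref{co3}. It follows that $F(t_0)\ge-Cm_0\,\mu(t_0)^2$.

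Let $\vec d=(d_0,d_1)$ be the difference of the data. Linearizing \eqref{orth} at $Q$ gives
\[
F(t_0)=\mathcal F(\vec d\,)+O(m_0\|\vec d\,\|_\XX^2).
\]
Here $\mathcal F$ is the bounded quadratic form on $\XX$ obtained from $F$ by setting
\[
\la=1,\quad\mu=-\frac{\int Zd_0\,dr}{\int Zs\,dr},\quad\ga=d_0+\mu s,\quad\phi=d_1,\quad B_1-B_2=\int fd_1\,dr .
\]
Hence $\mathcal F(\vec d\,)\ge-Cm_0\|\vec d\,\|_\XX^2$.

For $\vec d=\vec e$ we have $\mu=1$, $\ga=s(1-\zeta(r/t_0))$ and $\phi=-s\zeta(r/t_0)/t_0$. The term $2\mu\int f\phi\,dr$ equals $-(4\log t_0+O(1))/t_0$, and all other terms are $O(1/t_0)$. So $\mathcal F(\vec e)<0$ for large $t_0$. Taking $\vec d=\sigma\vec e+\vec h$, we obtain
\[
|\mathcal F(\vec e)|\,\sigma^2\le C(t_0)\big(|\sigma|\,\|\vec h\|_\XX+\|\vec h\|_\XX^2+m_0\sigma^2\big).
\]
This proves the proposition when $\rho_0$ is small.
\end{proof}

We can now finish the proof of the main result.

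\begin{proof}[Proof of Theorem~\ref{T1}]
Consider first the data $(Q,0)+\sigma\vec e$ at time $t_0$. As $\sigma\to0$ we have $\ell=\sigma+O(\sigma^2)$. Up to errors $O(\sigma^2)$ in $L^2(r\,dr)$, with $t_0$ fixed,
\[
k=-\sigma s\zeta_0,\qquad U=-\sigma rs\,\p_r\zeta_0,\qquad V=-\sigma t_0s\,\p_r\zeta_0-\sigma rs\zeta_0/t_0,
\]
where $\zeta_0=\zeta(r/t_0)$. Hence $M\lesssim|\sigma|$ with a constant independent of $t_0$, and $z\simeq\sigma$. So \eqref{E} holds at time $t_0$ if $t_0$ is large and $\sigma\ne0$ is small.

Fix $t_0$, then $\rho_0$, and then a small $\rho>0$, so that $(Q,0)\pm\rho\vec e\in\mathcal U_\pm$. Since these sets are open, there is $\rho'>0$ such that $(Q,0)+\vec h\pm\rho\vec e\in\mathcal U_\pm$ whenever $\vec h\in\mathcal Y$ and $\|\vec h\|_\XX<\rho'$.

By connectedness, the segment $\{(Q,0)+\vec h+\sigma\vec e:|\sigma|\le\rho\}$ meets $\mathcal M$. By Proposition~\ref{Pdiff}, it does so at a single point $\sigma=\sigma_*(\vec h)$, and $\sigma_*$ is Lipschitz. We have $\sigma_*(0)=0$ because $(Q,0)\in\mathcal M$. By connectedness again, the part of the segment with $\sigma<\sigma_*(\vec h)$ lies in $\mathcal U_-$, and the part with $\sigma>\sigma_*(\vec h)$ lies in $\mathcal U_+$.

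Lemma~\ref{LU} and Theorem~\ref{ckls} now give $(1)$ and $(3)$. On $\mathcal M$ we have $\la\to1$, and Theorem~\ref{ckls} gives $(2)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BKT} Bejenaru, I., Krieger, J., Tataru, D. {\em A codimension two stable manifold of near soliton equivariant wave maps}. Anal.\ PDE 6 (2013). arXiv:1109.3129.

\bibitem{Co} C\^ote, R. {\em Instability of nonconstant harmonic maps for the $(1+2)$-dimensional equivariant wave map system}. Int.\ Math.\ Res.\ Not.\ 2005, no.~57.

\bibitem{CKLS1} C\^ote, R., Kenig, C., Lawrie, A., Schlag, W. {\em Characterization of large energy solutions of the equivariant wave map problem: I}. Amer.\ J.\ Math.\ 137 (2015).

\bibitem{CKLS2} C\^ote, R., Kenig, C., Lawrie, A., Schlag, W. {\em Characterization of large energy solutions of the equivariant wave map problem: II}. Amer.\ J.\ Math.\ 137 (2015).

\bibitem{CKS} C\^ote, R., Kenig, C., Schlag, W. {\em Energy partition for the linear radial wave equation}. Math.\ Ann.\ 358 (2014).

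\bibitem{DR} Dafermos, M., Rodnianski, I. {\em A new physical-space approach to decay for the wave equation with applications to black hole spacetimes}. XVIth International Congress on Mathematical Physics, World Scientific, 2010.

\bibitem{DKMM} Duyckaerts, T., Kenig, C., Martel, Y., Merle, F. {\em Soliton resolution for critical co-rotational wave maps and radial cubic wave equation}. Comm.\ Math.\ Phys.\ 391 (2022).

\bibitem{JL1} Jendrej, J., Lawrie, A. {\em Two-bubble dynamics for threshold solutions to the wave maps equation}. Invent.\ Math.\ 213 (2018).

\bibitem{JL2} Jendrej, J., Lawrie, A. {\em Soliton resolution for energy-critical wave maps in the equivariant case}. J.\ Amer.\ Math.\ Soc.\ 38 (2025).

\bibitem{JLR} Jendrej, J., Lawrie, A., Rodriguez, C. {\em Dynamics of bubbling wave maps with prescribed radiation}. arXiv:1908.08512.

\bibitem{Je} Jeong, U. {\em Quantized slow blow-up dynamics for the energy-critical corotational wave maps problem}. arXiv:2312.16452.

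\bibitem{Ki} Kim, K. {\em Sharp universal rate for stable blow-up of corotational wave maps}. arXiv:2202.11150.

\bibitem{KST} Krieger, J., Schlag, W., Tataru, D. {\em Renormalization and blow up for charge one equivariant critical wave maps}. Invent.\ Math.\ 171 (2008).

\bibitem{MMNR} Martel, Y., Merle, F., Nakanishi, K., Rapha\"el, P. {\em Codimension one threshold manifold for the critical gKdV equation}. Comm.\ Math.\ Phys.\ 342 (2016).

\bibitem{MMR} Martel, Y., Merle, F., Rapha\"el, P. {\em Blow up for the critical generalized Korteweg--de Vries equation. I: Dynamics near the soliton}. Acta Math.\ 212 (2014).

\bibitem{Mo1} Morawetz, C. {\em The limiting amplitude principle}. Comm.\ Pure Appl.\ Math.\ 15 (1962).

\bibitem{Mo2} Morawetz, C. {\em Time decay for the nonlinear Klein--Gordon equation}. Proc.\ Roy.\ Soc.\ Ser.\ A 306 (1968).

\bibitem{Pi1} Pillai, M. {\em Infinite time blow-up solutions to the energy critical wave maps equation}. Mem.\ Amer.\ Math.\ Soc.\ 284 (2023).

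\bibitem{Pi2} Pillai, M. {\em Global, non-scattering solutions to the energy critical wave maps equation}. arXiv:2010.08086.

\bibitem{RR} Rapha\"el, P., Rodnianski, I. {\em Stable blow up dynamics for the critical co-rotational wave maps and equivariant Yang--Mills problems}. Publ.\ Math.\ Inst.\ Hautes \'Etudes Sci.\ 115 (2012).

\bibitem{RS} Rodnianski, I., Sterbenz, J. {\em On the formation of singularities in the critical $O(3)$ $\sigma$-model}. Ann.\ of Math.\ 172 (2010).

\bibitem{Ro} Rodriguez, C. {\em Threshold dynamics for corotational wave maps}. arXiv:1809.01745.

\bibitem{STZ} Shatah, J., Tahvildar-Zadeh, A.\ S. {\em On the Cauchy problem for equivariant wave maps}. Comm.\ Pure Appl.\ Math.\ 47 (1994).

\end{thebibliography}
\end{document}
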